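\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\ra}{\rightarrow}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[The Tate conjecture for $K3$ surfaces]{The Tate conjecture for $K3$ surfaces via Donaldson's line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Artin's conjecture on supersingular $K3$ surfaces and of the Tate conjecture for $K3$ surfaces over finite fields. The argument is the same for every characteristic, height and Picard number, and it does not use the Kuga--Satake construction. A non-algebraic Tate class would produce infinitely many moduli spaces of twisted vector bundles over one finite field, all polarized with the same Hilbert polynomial. An elementary finiteness theorem rules this out.
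\end{abstract}

\maketitle

\section{Introduction}

This paper gives a short proof of the following theorem, conjectured by Artin in \cite{Ar74}. A $K3$ surface in positive characteristic is \emph{supersingular} if its formal Brauer group has infinite height or, equivalently, if all the slopes of its second crystalline cohomology group are equal to $1$.

\begin{thm}\label{main}
A supersingular $K3$ surface over an algebraically closed field of characteristic $p>0$ has Picard number $22$.
\end{thm}

For $p\geq 5$, this is the main theorem of Charles's paper \cite{Ch13}. We obtain it from a statement about all $K3$ surfaces over finite fields. If $X$ is a variety over a field $k$, we write $\overline X$ for its base change to an algebraic closure $\overline k$.

\begin{thm}\label{roots}
Let $X$ be a $K3$ surface over a finite field $k$, and let $\ell$ be a prime invertible in $k$. The Picard number of $\overline X$ is the number of roots of unity, counted with multiplicity, among the eigenvalues of Frobenius on $H^2(\overline X,\Q_\ell(1))$.
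\end{thm}

\begin{cor}\label{tate}
Every $K3$ surface over a finite field satisfies the Tate conjecture.
\end{cor}

These three statements are known, and our contribution is the proof. Elliptic $K3$ surfaces were treated by Artin and Swinnerton-Dyer \cite{ASD73}, and surfaces of finite height with $p\geq5$ by Nygaard and Ogus \cite{NO85}. The supersingular case is due to Maulik \cite{Mau14} for $p$ large with respect to the degree, and to Charles \cite{Ch13} for $p\geq 5$. Both use Borcherds products and $p$-adic Hodge theory. Madapusi Pera \cite{MP15} treated all odd $p$ by means of integral models of Shimura varieties, and this method was extended to $p=2$ in \cite{KMP16}, see also \cite{IIK21}. Apart from \cite{ASD73}, all of these proofs rest on the Kuga--Satake construction.

The work closest to ours is Charles's second proof \cite{Ch16}, which builds on \cite{ASD73} and on Lieblich--Maulik--Snowden \cite{LMS14}. In \cite{LMS14}, a non-algebraic Tate class gives a sequence of Brauer classes, and moduli spaces of twisted sheaves then give $K3$ surfaces whose N\'eron--Severi lattices have unbounded discriminant. Charles shows directly that this is impossible when the Picard number is at least $2$. In general, for $p\geq5$, he passes to four-dimensional moduli spaces of sheaves on these surfaces, and uses lattice theory to find big line bundles of bounded degree on them. The required finiteness is then proved with the Kuga--Satake construction in mixed characteristic. He raises the problem of removing this last ingredient, and notes that the relevant boundedness is unclear in positive characteristic even for ample bundles.

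\bigskip

We take from these papers the strategy of contradicting a finiteness statement with moduli of twisted sheaves, and from \cite{Ch16} the idea of allowing moduli spaces of higher dimension. The simplification comes from the choice of the moduli space. Let $\gamma$ be an $\ell$-adic Tate class orthogonal to all divisors, scaled so that $c=\gamma^2$ is an even integer $\geq0$. For $r$ a large power of $\ell$, we twist by $\gamma$ modulo $r$ and consider sheaves $F$ of rank $r$ with trivial determinant and $\chi(F,F)=-c$. Their moduli space $M_r$ has dimension $c+2$. Mukai's inequality $\chi(F,F)\leq2$ for simple sheaves forces all of them to be locally free, with stable restriction to every smooth ample curve. As a result, the Donaldson line bundle attached to a fixed polarization of $X$ is \emph{ample} on $M_r$. Its Hilbert polynomial does not depend on $r$, and the pair lifts to characteristic zero. The following theorem therefore applies.

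\begin{thm}\label{finite}
Let $k$ be a finite field and let $P$ be a polynomial of degree $d\geq1$. Up to isomorphism, there are only finitely many smooth, projective, geometrically connected varieties $M$ over $k$ with trivial canonical bundle that carry an ample line bundle $L$ with
$$h^0(M,L^t)\geq\chi(M,L^t)=P(t)\quad\text{for all } t\geq1.$$
\end{thm}

The proof of Theorem \ref{finite} uses only degree estimates and a count of lattice points. On the other hand, the second cohomology groups show that the $M_r$ fall into infinitely many isomorphism classes, and Theorem \ref{roots} follows.

The main results quoted in the proof of Theorem \ref{roots} are Deligne's lifting theorem \cite{De81}, the existence of moduli spaces of twisted sheaves \cite{Lie07}, Yoshioka's description of these spaces over $\C$ \cite{Yo06}, and the ampleness of the theta bundle on moduli spaces of vector bundles on a curve. The first three already underlie the approach of \cite{LMS14, Ch16}. We use no Kuga--Satake varieties, Shimura varieties, automorphic forms or $p$-adic Hodge theory, and no known case of the Tate conjecture. We do not address the further results of \cite{Ch13} on holomorphic symplectic varieties and cubic fourfolds.

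\bigskip

Section \ref{reductions} reduces everything to Theorem \ref{roots} and chooses the class $\gamma$. Section \ref{bounded} proves Theorem \ref{finite} and is independent of the rest. Section \ref{moduli} studies the spaces $M_r$, the key step being Proposition \ref{ample}. Section \ref{conclusion} derives the contradiction.

\section{First reductions}\label{reductions}

\subsection{Consequences of Theorem \ref{roots}}

The two deductions below are standard.

\begin{proof}[Proof of Corollary \ref{tate}]
Frobenius has finite order on $\NS(\overline X)$. By Theorem \ref{roots}, every invariant class in $H^2(\overline X,\Q_\ell(1))$ thus lies in $\NS(\overline X)\otimes\Q_\ell$. Averaging over Galois conjugates expresses it in terms of divisors defined over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that the surface is defined over a finite field. The eigenvalues of geometric Frobenius on $H^2(\overline X,\Q_\ell(1))$ are algebraic numbers. They are integral away from $p$, and they are integral at $p$ by the condition on the slopes. All their complex absolute values are $1$ by \cite{De74}. So they are roots of unity, and Theorem \ref{roots} applies.

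The general case follows by Artin's specialization argument \cite[Theorem 1.1]{Ar74}, which we recall. Spread the surface out over a smooth variety over $\overline{\mathbb F}_p$, and pull back to $A=\overline{\mathbb F}_p[[t]]$ along an arc that preserves generic points. We get a projective family $Y\ra\Spec A$ whose geometric generic fiber is supersingular, with the same Picard number as the given surface. Multiplication by $p$ vanishes on the formal Brauer group of $Y/A$, because it does so generically. In particular the closed fiber $Y_0$ is supersingular, and has Picard number $22$.

The obstruction to extending a line bundle from $Y_0$ to $Y\otimes A/t^n$ lies in $H^2(Y_0,1+t\mathcal O_Y/t^n\mathcal O_Y)$. This is the value of the formal Brauer group on the nilpotent algebra $tA/t^nA$, so it is killed by $p$. Hence the $p$-th power of any line bundle on $Y_0$ extends to all orders, and uniquely so since $H^1(Y_0,\mathcal O)=0$. It extends to $Y$ by Grothendieck's existence theorem. The geometric generic fiber thus has Picard number $22$ as well.
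\end{proof}

\subsection{A lift and a transcendental class}\label{setup}

Assume that Theorem \ref{roots} fails for a $K3$ surface $X$ over a finite field $k$ of characteristic $p$. Let $\phi$ be the geometric Frobenius. Its eigenvalues can be read off from the zeta function, so we may take $\ell$ prime to $2p$ and to the discriminant of $\NS(\overline X)$. There is then an orthogonal decomposition
$$H:=H^2(\overline X,\Z_\ell(1))=(\NS(\overline X)\otimes\Z_\ell)\oplus T,$$
and some eigenvalue of $\phi$ on $T$ is a root of unity. After a finite extension of $k$, we have $T^\phi\neq0$.

Embed $X$ in a projective space. By Deligne's theorem \cite{De81}, the polarized surface $\overline X$ lifts to a finite extension of the Witt ring $W(\overline k)$. Its Hilbert point therefore lies in the closure of the generic fiber of the Hilbert scheme over $\Z_p$, and is the specialization of a closed point of that fiber. After enlarging $k$ again, we may thus assume that $X$ is the special fiber of a smooth projective family $\mathcal X\ra\Spec R$, where $R$ is the ring of integers of a finite extension $K$ of $\Q_p$. We may also assume that $\mathcal X$ has a hyperplane section $\mathcal C$ which is smooth over $R$. Let $h$ be the hyperplane class.

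Fix an embedding $\overline K\subset\C$. For any smooth proper family over $R$, we identify the $\ell$-adic cohomology of the complex fiber with that of the geometric special fiber. Divisor classes on the former are then divisor classes on the latter. In particular $H=H^2(\mathcal X_\C,\Z)\otimes\Z_\ell$ and $\NS(\mathcal X_\C)\subset\NS(\overline X)$.

\begin{lem}\label{gamma}
There is a class $\gamma\in T^\phi$, not divisible by $\ell$, such that $c=\gamma^2$ satisfies one of the following conditions.
\begin{enumerate}
\item $c$ is a positive even integer.
\item $c=0$, and $\gamma$ lies in $(\phi-1)(H\otimes\Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $T^\phi$ contains a class $\gamma$ with $\gamma^2\neq0$. We may take $\gamma$ not divisible by $\ell$. The numbers $u^2\gamma^2$ with $u\in\Z_\ell^\times$ form an open subset of $\Z_\ell$, which contains a positive even integer. Rescaling $\gamma$ gives (1).

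Otherwise $T^\phi$ is totally isotropic. Since $\phi$ is an isometry of $T\otimes\Q$, the image of $\phi-1$ on this space is the orthogonal of $T^\phi$. It therefore contains $T^\phi$, which gives (2).
\end{proof}

The data $k$, $\mathcal X$, $h$, $\gamma$ and $c$ stay fixed throughout sections \ref{moduli} and \ref{conclusion}.

\section{Finiteness of polarized varieties with many sections}\label{bounded}

In this section we prove Theorem \ref{finite}. Let $(M,L)$ be as in its statement. Then $M$ has dimension $d$, and the leading coefficient of $P$ is $\lambda/d!$, where $\lambda=c_1(L)^d$.

\subsection{A degree estimate}

Let $f:M\dashrightarrow\mathbb P^N$ be a rational map given by sections of $L^t$. Let $Z\subset M\times\mathbb P^N$ be the closure of its graph, and let $Y$ be the image of $Z$ in $\mathbb P^N$. Denote by $A$ and $B$ the pullbacks to $Z$ of the hyperplane class and of $c_1(L)$.

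\begin{lem}\label{degree}
We have $A^jB^{d-j}\leq\lambda t^j$ for $0\leq j\leq d$. In particular, $\deg Y\leq\lambda t^{\dim Y}$. If $\dim Y=d$, then $\deg f\cdot\deg Y\leq\lambda t^d$.
\end{lem}

\begin{proof}
The variety $Z$ is the blow-up of the base scheme of $f$, so $tB-A$ is the class of an effective Cartier divisor. As $A$ and $B$ are nef, we get $A^{j+1}B^{d-j-1}\leq tA^jB^{d-j}$, which proves the first claim. For $j=\dim Y$, the number $A^jB^{d-j}$ is the product of $\deg Y$ and of the $B$-degree of the generic fiber of $Z\ra Y$. The second factor is a positive integer because $L$ is ample, and it equals $\deg f$ if $j=d$.
\end{proof}

\subsection{Effective birationality}

The next proposition is in substance the first step in the proof of Matsusaka's big theorem \cite{Mat72, LiM75}. We give a short proof, valid in any characteristic, using Okounkov's method of valuations and convex bodies as developed in \cite{LaM09, KK12}.

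\begin{prop}\label{birational}
There is an integer $t_0$, depending only on $P$, such that for some $t\leq t_0$ the linear system $|L^t|$ maps $M$ birationally onto its image.
\end{prop}

\begin{proof}
We may work over $\overline k$. Choose positive integers $m$ and $t_1$ such that
$$\Big(1+\frac dm\Big)^d\leq\frac32,\qquad P(t)>\max\Big(\lambda t^{d-1}+d,\ \frac34\cdot\frac{\lambda t^d}{d!}\Big)\quad\text{for all }t\geq t_1.$$
For $t\geq t_1$, let $Y_t$ be the image of $M$ under $|L^t|$. It is irreducible and lies in no hyperplane, so $h^0(L^t)\leq\deg Y_t+\dim Y_t$. Lemma \ref{degree} then shows that $\dim Y_t=d$, and that the degree $e_t$ of $M\dashrightarrow Y_t$ is at most $\lambda t^d$.

The function field of $Y_t$ is contained in that of $Y_{mt}$, so $e_{mt}\leq e_t$. Hence there is some $t=m^it_1$, with $0\leq i<\lambda t_1^d$, for which these two fields are equal. We show that $e_t=1$ for this $t$.

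Choose a smooth closed point of $Y_t$ and sections $s_0,\ldots,s_d$ of $L^t$ such that the functions $x_j=s_j/s_0$, $1\leq j\leq d$, are local parameters at this point. Sending a power series in the $x_j$ to its lexicographically smallest exponent defines a valuation $\nu:\overline k(Y_t)^\times\ra\Z^d$. Put
$$V=s_0^{-m}H^0(L^{mt})\subset\overline k(Y_{mt})=\overline k(Y_t),\qquad S=\nu(V\setminus\{0\}),$$
and let $\Delta\subset\R^d$ be the convex hull of $S$. By Gaussian elimination, the dimension of a finite-dimensional space of functions is the number of values that $\nu$ takes on it. In particular $\#S\geq P(mt)$.

The space $V$ contains all monomials of degree at most $m$ in the $x_j$. It follows that $[0,1]^d\subset\frac dm\Delta$. The unit cubes $s+[0,1]^d$ with $s\in S$ have disjoint interiors and lie in $\Delta+\frac dm\Delta=(1+\frac dm)\Delta$. Therefore
$$\#S\leq\tfrac32\vol\Delta.$$

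The span of the products of $n$ elements of $V$ is the degree $n$ part of the homogeneous coordinate ring of $Y_{mt}$. Its dimension is at least the cardinality of the $n$-fold sum $S+\cdots+S$. Since $S$ contains $0$ and a basis of $\Z^d$, this cardinality is asymptotic to $n^d\vol\Delta$ by \cite{Kh92}. Thus $d!\vol\Delta\leq\deg Y_{mt}$. Using Lemma \ref{degree} and $e_{mt}=e_t$, we obtain
$$\frac34\cdot\frac{\lambda(mt)^d}{d!}<\#S\leq\frac32\cdot\frac{\deg Y_{mt}}{d!}\leq\frac{3}{2e_t}\cdot\frac{\lambda(mt)^d}{d!}.$$
Hence $e_t<2$.
\end{proof}

\subsection{From birational maps to isomorphisms}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $(M_i,L_i)_{i\geq0}$ be an infinite sequence of pairs as in the theorem. We show that two of the $M_i$ are isomorphic. By Proposition \ref{birational} and Lemma \ref{degree}, some $|L_i^t|$ with $t\leq t_0$ maps $M_i$ birationally onto a variety of degree at most $\lambda t_0^d$, in a projective space of dimension at most $\lambda t_0^d+d$. Over a finite field there are only finitely many such varieties, as their Chow forms show. Passing to a subsequence, we may assume that $t$ and the image $Y$ do not depend on $i$.

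Fix a projective embedding of $M_0$. The birational map $Y\dashrightarrow M_0$ is given by forms of some degree $u$. The composite $f_i:M_i\dashrightarrow Y\dashrightarrow M_0$ is then given by sections of $L_i^{ut}$.

Recall why $f_i$ is an isomorphism in codimension one. It is defined on an open set $U$ whose complement has codimension at least $2$. A nowhere vanishing top form on $M_0$ pulls back to a nonzero top form on $U$. This form extends to $M_i$, and so vanishes nowhere. Thus $f_i|_U$ is \'etale and birational, hence an open immersion. The same applies to $f_i^{-1}$.

Choose a divisor $D_i\in|L_i^t|$ defined over $k$, and let $D_i'$ be its strict transform on $M_0$. On the graph of $f_i$, the pullback of $D_i$ is effective of class $tB$, and its pushforward to $M_0$ contains $D_i'$. Lemma \ref{degree} gives
$$\deg D_i'\leq tA^{d-1}B\leq\lambda t(ut)^{d-1}.$$
There are only finitely many effective divisors of bounded degree on $M_0$ over $k$, so $D_i'=D_j'$ for some $i\neq j$. Finally, $D_i'$ determines $M_i$. Indeed, $D_i$ is ample and $f_i$ is an isomorphism in codimension one, so
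$$M_i\simeq\operatorname{Proj}\bigoplus_{n\geq0}H^0(M_i,nD_i)\simeq\operatorname{Proj}\bigoplus_{n\geq0}H^0(M_0,nD_i').$$
Hence $M_i\simeq M_j$.
\end{proof}

\section{Moduli of twisted bundles and Donaldson's line bundle}\label{moduli}

We return to the setting of section \ref{setup}. Throughout this section, $r$ is a power of $\ell$ with $r>c+2$.

\subsection{Twisted sheaves of minimal rank}

By proper base change and the Hochschild--Serre spectral sequence, the group $H^2(\mathcal X,\bmu_r)=H^2(X,\bmu_r)$ maps onto $(H/rH)^\phi$. Choose a $\bmu_r$-gerbe $\mathcal G\ra\mathcal X$ whose class maps to $\gamma$ modulo $r$.

A \emph{twisted sheaf} is a coherent sheaf on $\mathcal G$, or on a pullback of $\mathcal G$, on which $\bmu_r$ acts by its standard character, see \cite{Lie07}. The determinant of a twisted sheaf of rank $r$ is an ordinary line bundle. If $E$ and $F$ are twisted sheaves on a geometric fiber of $\mathcal X$, then $R\sHom(E,F)$ is an ordinary complex. Serre duality and the Riemann--Roch formula
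$$\chi(E,F)=\int\ch(E)^\vee\ch(F)\td$$
hold as usual, with Chern classes taken with rational coefficients. Here $\vee$ changes the sign of the component in $H^2$.

The automatic stability in the next lemma is the phenomenon studied by Hoffmann and Stuhler in \cite{HS05}.

\begin{lem}\label{mukai}
On any geometric fiber of $\mathcal X$, a torsion-free twisted sheaf $F$ of rank $r$ has no nonzero subsheaf of smaller rank. In particular, it is slope-stable for every polarization, and $\chi(F,F)\leq2$.
\end{lem}

\begin{proof}
Let $\alpha$ be the Brauer class of the gerbe on this fiber. The determinant of a twisted sheaf of rank $s$ trivializes $s\alpha$. By the Kummer sequence, this forces $s\gamma\in\NS(\overline X)+rH$. Projecting to $T$, we see that $r$ divides $s$. This proves the first claim. Being stable, $F$ is simple, so $\mathrm{Hom}(F,F)$ and its Serre dual $\mathrm{Ext}^2(F,F)$ have dimension $1$.
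\end{proof}

Call a twisted sheaf $F$ on a geometric fiber \emph{admissible} if it is torsion-free of rank $r$, has trivial determinant, and satisfies $\chi(F,F)=-c$. These conditions determine $\ch(F)$. The proof of the following lemma uses an elementary transformation, as in Bogomolov's restriction theorem \cite[Section 7.3]{HL10}.

\begin{lem}\label{restriction}
An admissible sheaf $F$ is locally free, and its restriction to any smooth ample curve $C$ is stable.
\end{lem}

\begin{proof}
If $F^{\vee\vee}/F$ has length $n$, then $\chi(F^{\vee\vee},F^{\vee\vee})=-c+2rn$. Lemma \ref{mukai} and the inequality $r>c+2$ give $n=0$.

The twisted bundle $F|_C$ has degree $0$. If it is not stable, it has a quotient bundle $Q$ of rank $s$ with $0<s<r$ and $\deg Q\leq0$. View $Q$ as a twisted sheaf on the surface. Riemann--Roch and adjunction give
$$\chi(F,Q)=\chi(Q,F)=r\deg Q-\tfrac12rs\,C^2,\qquad\chi(Q,Q)=-s^2C^2.$$
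The kernel $F'$ of $F\ra Q$ is torsion-free of rank $r$, and
$$\chi(F',F')=-c-2r\deg Q+s(r-s)C^2\geq-c+2(r-1)>2.$$
This contradicts Lemma \ref{mukai}.
\end{proof}

\subsection{The moduli space}

We use the following results of Lieblich \cite[Section 2.3]{Lie07}, summarized in \cite[Section 3.2.1]{Lie08}. Semistable torsion-free twisted sheaves of rank $r$ on the fibers of $\mathcal X$, with trivialized determinant and given Hilbert polynomial, form an algebraic stack of finite type over $R$. This stack satisfies the existence part of the valuative criterion of properness. Its stable locus is a $\bmu_r$-gerbe over a separated algebraic space.

By Lemma \ref{mukai}, the stack $\mathfrak M$ of admissible sheaves with trivialized determinant is therefore a $\bmu_r$-gerbe over an algebraic space $\mathcal M$ which is \emph{proper} over $R$. We will see in section \ref{complex} that it is not empty.

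The space $\mathcal M$ is also \emph{smooth} over $R$. Indeed, the obstructions to deforming an admissible bundle $F$ with fixed determinant lie in $H^2(\sEnd_0F)$, where $\sEnd_0F$ is the bundle of traceless endomorphisms. Since $r$ is invertible in $R$, this group is dual to $H^0(\sEnd_0F)$, which vanishes because $F$ is simple.

Let $M$ be the special fiber of $\mathcal M$, and let $\mathcal F$ be the universal bundle on $\mathcal G\times_R\mathfrak M$. Its determinant is trivial, and $\sEnd\,\mathcal F$ descends to $\mathcal X\times_R\mathcal M$. So $c_2(\mathcal F)=\frac1{2r}c_2(\sEnd\,\mathcal F)$ is a rational algebraic class on $\mathcal X\times_R\mathcal M$. Write $p_1$ and $p_2$ for the projections. On the rational cohomology of each geometric fiber we have \emph{Donaldson's map}
$$\mu(x)=p_{2*}\big(c_2(\mathcal F)\cup p_1^*x\big).$$
It is compatible with specialization, and it gives a $\phi$-equivariant map
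$$\mu:H\otimes\Q\ra H^2(\overline M,\Q_\ell(1)).$$
For a curve $\Gamma\subset\overline M$, the class $p_{1*}(c_2(\mathcal F)\cup p_2^*[\Gamma])$ lies in $\NS(\overline X)\otimes\Q$, and so is orthogonal to $\gamma$. By the projection formula,
\begin{equation}\label{curves}
\mu(\gamma)\cdot\Gamma=0\quad\text{for every curve }\Gamma\subset\overline M.
\end{equation}

\subsection{An ample line bundle}

Following Donaldson, Le Potier and Li, see \cite[Chapter 8]{HL10}, we obtain positivity by restricting to curves. We need one classical fact, valid in any characteristic \cite{Fa93, Se93}. On a smooth projective curve of genus $g\geq2$, the moduli space of semistable bundles of rank $r$ with a fixed determinant of degree $r(g-1)$ is projective, and the inverse of the determinant of cohomology descends to an ample line bundle $\Theta$ on it.

\begin{prop}\label{ample}
There is a relatively ample line bundle $\mathcal L$ on $\mathcal M$ whose first Chern class on each geometric fiber is $\mu(h)$.
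\end{prop}

\begin{proof}
Let $C$ be either the relative curve $\mathcal C$, or a smooth ample curve in a geometric fiber of $\mathcal X$. In the second case we base change $\mathcal M$ to that fiber. In both cases the Brauer group of $C$ vanishes. For $\mathcal C$, this holds because its Brauer group is that of its special fiber, a smooth projective curve over a finite field \cite{Gr68}. So there is a twisted line bundle $N$ on $C$.

The ordinary line bundle $N^r$ represents the class of the gerbe on $C$, up to sign. Since $\gamma\cdot C=0$, its degree is divisible by $r$. In other words, $\deg N$ is an integer. Consider the line bundle
$$L_C=\det Rp_{2*}\big(\mathcal F|_C\otimes N^{-1}\big)^{-1}$$
on the moduli stack. The group $\bmu_r$ acts on it with weight $-\chi(F|_C\otimes N^{-1})=r(\deg N+g-1)$, where $g$ is the genus of $C$. This is a multiple of $r$, so $L_C$ descends to the moduli space. As $c_1(\mathcal F)=0$, Grothendieck--Riemann--Roch gives $c_1(L_C)=\mu([C])$. We set $\mathcal L=L_{\mathcal C}$.

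It remains to prove ampleness on each geometric fiber. Admissible bundles form a bounded family. By Serre duality and Serre vanishing, we can choose a smooth curve $C\in|mh|$, with $m$ large, such that
$$H^1\big(\sHom(F,F')(-C)\big)=0\quad\text{for all admissible }F,F'.$$
An isomorphism $F|_C\simeq F'|_C$ then extends to a map $F\ra F'$. The determinant of this map is a nonzero constant, so $F\simeq F'$.

Take $N$ of degree $1-g$ on $C$. By Lemma \ref{restriction}, the rule $F\mapsto F|_C\otimes N^{-1}$ defines a morphism to the moduli space of semistable bundles on $C$ with determinant $N^{-r}$. This morphism is proper and injective, hence finite, and it pulls $\Theta$ back to $L_C$. Thus $L_C$ is ample. Since $c_1(L_C)=m\,c_1(\mathcal L)$, so is $\mathcal L$ on this fiber.
\end{proof}

\noindent\textbf{Remark.} The integer $m$ may depend on $r$. This does no harm, since it is used only to check that $\mathcal L$ is ample.

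\subsection{The complex fiber}\label{complex}

Let $\widetilde H=H^*(\mathcal X_\C,\Z)$ be the Mukai lattice, with the pairing
$$(s,x,b)\cdot(s',x',b')=x\cdot x'-sb'-s'b.$$
Multiplication by $e^x=(1,x,x^2/2)$ preserves this pairing. Choose $\xi\in H^2(\mathcal X_\C,\Z)$ congruent to $\gamma$ modulo $rH$. The Mukai vector of a twisted sheaf $F$ on $\mathcal X_\C$ is $e^{\xi/r}\ch(F)\sqrt{\td}$. With the appropriate sign convention for the class of a gerbe, which we adopt, it lies in $\widetilde H$, see \cite[Section 3]{Yo06}. The admissible sheaves are the torsion-free ones with Mukai vector
$$v=e^{\xi/r}\Big(r,0,-\frac c{2r}\Big)=\Big(r,\xi,\frac{\xi^2-c}{2r}\Big).$$
The integers $\xi^2$ and $c$ are even and congruent modulo the odd number $r$, so $v$ lies in $\widetilde H$. It is primitive because $\ell$ does not divide $\xi$. Moreover $v^2=c$, and $e^{-\xi/r}v$ is an algebraic class. By Lemma \ref{mukai}, every polarization is general for $v$. Yoshioka's results on primitive Mukai vectors of positive rank therefore apply, and read as follows.

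\begin{thm}[\cite{Yo06}, Theorems 3.16 and 3.19]\label{yoshioka}
The space $\mathcal M_\C$ is a nonempty irreducible holomorphic symplectic manifold, deformation equivalent to the Hilbert scheme of $n=c/2+1$ points on a $K3$ surface. For $u\in v^\perp\subset\widetilde H$, let $\theta(u)$ be the component in $H^2$ of
$$p_{2*}\big(\ch(\mathcal F)\cup p_1^*(e^{\xi/r}\sqrt{\td}\,u^\vee)\big).$$
Then $\theta$ maps $v^\perp$ onto $H^2(\mathcal M_\C,\Z)$ and carries the Mukai pairing to the Beauville--Bogomolov form $q$. Its kernel is $0$ if $c>0$, and $\Z v$ if $c=0$.
\end{thm}

For a class $x$ of degree $2$, the vector $e^{\xi/r}x$ is orthogonal to $v$. Since $\ch_2(\mathcal F)=-c_2(\mathcal F)$, the definitions give
\begin{equation}\label{thetamu}
\theta(e^{\xi/r}x)=\mu(x).
\end{equation}

\begin{cor}\label{hilbert}
The pair $(M,\mathcal L|_M)$ satisfies the hypotheses of Theorem \ref{finite} for a polynomial $P$ that does not depend on $r$.
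\end{cor}

\begin{proof}
The family $\mathcal M$ is smooth and projective with connected nonempty complex fiber, so $M$ is nonempty and geometrically connected. By semicontinuity, the canonical bundle of $M$ and its dual both have a nonzero section. Hence it is trivial.

By (\ref{thetamu}), we have $q(c_1(\mathcal L))=h^2$. The Riemann--Roch formula for deformations of Hilbert schemes of points on $K3$ surfaces \cite{EGL01} shows that the Hilbert polynomial of $\mathcal L$ is
$$P(t)=\binom{t^2h^2/2+n+1}{n},\qquad n=\frac c2+1.$$
For $t\geq1$, Kodaira vanishing gives $h^0(\mathcal M_\C,\mathcal L^t)=P(t)$. By semicontinuity, $h^0(M,\mathcal L^t)\geq P(t)$.
\end{proof}

The integral cohomology of $\overline M$, on the other hand, does depend on $r$. Put
$$\Lambda=H^2(\overline M,\Z_\ell(1)),\qquad H_r=\{x\in H : x\cdot\gamma\in r\Z_\ell\}.$$

\begin{cor}\label{lattice}
The module $\Lambda$ is torsion-free, the map $\mu$ is injective, and the following hold.
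\begin{enumerate}
\item If $c>0$, there is a class $\eta$ such that $\Lambda=\Z_\ell\,\eta\oplus\mu(H_r)$ and such that $\delta=r^2\eta+r\mu(\gamma)$ is the class of a divisor on $\overline M$.
\item If $c=0$, then $\Lambda=\mu\big(H_r+\Z_\ell\,\gamma/r\big)$.
\end{enumerate}
\end{cor}

\begin{proof}
The first two claims follow from (\ref{thetamu}) and from the description of the kernel of $\theta$. Let $y=(\xi-\gamma)/r\in H$. Multiplication by $e^y$ is an isometry of $\widetilde H\otimes\Z_\ell$ that sends $(r,\gamma,0)$ to $v$. The orthogonal of $(r,\gamma,0)$ consists of the vectors $(s,x,b)$ with $x\cdot\gamma=rb$, so it equals $\Z_\ell(1,0,0)\oplus e^{\gamma/r}H_r$. Hence
$$v^\perp\otimes\Z_\ell=\Z_\ell\,e^y\oplus e^{\xi/r}H_r.$$
Set $\eta=\theta(e^y)$. Then $\Lambda=\Z_\ell\,\eta+\mu(H_r)$, and the sum is direct if $c>0$. Now consider the vector
$$u=rv+(0,0,c)=e^y\,(r^2,r\gamma,c)=r^2e^y+re^{\xi/r}\gamma.$$
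The first expression shows that $u$ lies in the integral lattice $v^\perp$. The last one shows that $\theta(u)=r^2\eta+r\mu(\gamma)$.

If $c=0$, then $u=rv$ is killed by $\theta$. Thus $\eta=-\mu(\gamma)/r$, which proves (2). In general $e^{-\xi/r}u=(r^2,0,c/2)$ is algebraic, so the integral class $\theta(u)$ has type $(1,1)$. It is therefore a divisor class on $\mathcal M_\C$, and by specialization on $\overline M$. This proves (1).
\end{proof}

\section{Proof of Theorem \ref{roots}}\label{conclusion}

We keep the assumption of section \ref{setup} that the theorem fails, and we now let $r$ range over all powers of $\ell$ greater than $c+2$. Write $M_r$ for the variety $M$ of section \ref{moduli}. By Corollary \ref{hilbert} and Theorem \ref{finite}, the $M_r$ fall into finitely many isomorphism classes over $k$. In each of the two cases of Lemma \ref{gamma}, we contradict this by exhibiting a positive integer that depends only on the $k$-variety $M_r$ and is divisible by $r$.

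\subsection{The case $c>0$}

As in \cite{LMS14, Ch16}, we use a discriminant. Let $a>0$ be the absolute value of the determinant of the intersection pairing between divisors and curves on $\overline M_r$, both taken modulo numerical equivalence.

Let $\eta$ and $\delta$ be as in Corollary \ref{lattice}. By (\ref{curves}), the integer $\delta\cdot\Gamma=r^2(\eta\cdot\Gamma)$ is divisible by $r^2$ for every curve $\Gamma$. So $\delta/r^2$ is an integral linear form on the lattice of curves, and $a\delta/r^2$ is numerically equivalent to an integral divisor. Numerically equivalent divisors have the same rational cohomology class. Hence
$$\frac{a\delta}{r^2}=a\eta+\mu\Big(\frac{a\gamma}r\Big)$$
lies in $\Lambda=\Z_\ell\,\eta\oplus\mu(H_r)$. It follows that $a\gamma/r\in H$. Since $\ell$ does not divide $\gamma$, we conclude that $r$ divides $a$.

\subsection{The case $c=0$}

Let $a$ be the order of the torsion subgroup of $\Lambda/(\phi-1)\Lambda$. By Corollary \ref{lattice}, the map $\mu$ identifies $\Lambda$ with $H_r+\Z_\ell\,\gamma/r$, compatibly with $\phi$. By Lemma \ref{gamma}, the image of $\gamma/r$ in $\Lambda/(\phi-1)\Lambda$ is torsion. Since $\phi$ fixes $\gamma$, we have $(\phi-1)\Lambda\subset H$. Thus $a\gamma/r\in H$, and again $r$ divides $a$. This completes the proof of Theorem \ref{roots}. \qed

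\bigskip

\noindent\textbf{Remark.} The second case would be unnecessary if we assumed that $\phi$ is semisimple. We treat it because Deligne's proof of semisimplicity \cite{De72} uses the Kuga--Satake construction. In this case the $M_r$ are $K3$ surfaces of degree $h^2$, and the argument is modeled on Tate's use of isogenies \cite{Ta66}. Twisted Fourier--Mukai partners are used in a similar spirit by Yang \cite{Ya21}.

\end{document}
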